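\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}

\title{Pseudo-rotations of the sphere with different poles:\\
variation on a theorem of A.\,Denjoy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
An area-preserving diffeomorphism of the two-sphere is a
\emph{pseudo-rotation} if each of its non-trivial iterates has only two fixed
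points, the \emph{poles}. A single pseudo-rotation need not be conjugate to a
rigid rotation. We prove that an infinite group of $C^r$ pseudo-rotations,
$r\geq 2$, either preserves a pair of points or is $C^{r-1}$ conjugate to a
dense subgroup of $\SO(3)$. No arithmetic condition and no closeness to
rotations are assumed. We deduce that if $f$ is a smooth irrational
pseudo-rotation and $g$ is any smooth area-preserving diffeomorphism which does
not preserve the pair of poles of $f$, then either some word in $f$ and $g$ has
positive entropy, or $f$ and $g$ are simultaneously smoothly conjugate to
rotations. The same alternative holds for every minimal group of smooth
area-preserving diffeomorphisms of the sphere.
\end{abstract}

\section{Introduction}

By the work of Poincar\'e and Denjoy, a circle homeomorphism with irrational
rotation number $\alpha$ resembles the rotation $R_\alpha$ in three senses,
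each stronger than the previous one:

\smallskip
\noindent $\bullet$ its orbits are ordered like those of $R_\alpha$;

\smallskip
\noindent $\bullet$ its conjugates accumulate on $R_\alpha$;

\smallskip
\noindent $\bullet$ if it is a $C^2$ diffeomorphism, one of its conjugates is
equal to $R_\alpha$.

\smallskip
B\'eguin, Crovisier, Le Roux and Patou (\cite{BCLP}), following Kwapisz
(\cite{Kwa}), asked what remains of this in dimension two. They proved that
the first two statements survive for irrational pseudo-rotations of the closed
annulus; the open annulus, that is, the sphere minus two poles, is treated in
\cite{BCL}. Approximation results in the opposite direction were obtained by
Bramham and by Bramham and Zhang (\cite{Bra,BZ}). The third statement is false:
Anosov and Katok (\cite{AK}) built smooth pseudo-rotations which are ergodic,
and in low regularity further pathologies appear (\cite{LWY}).

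The purpose of this article is to show that Denjoy's theorem becomes true
again as soon as two different pairs of poles are present. We denote by
$\diff^r_\omega(\SS^2)$ the group of $C^r$ diffeomorphisms of the sphere which
preserve orientation and area, where $r$ is an integer or $\infty$. An element
of this group is a \emph{pseudo-rotation} if each of its iterates is the
identity or has exactly two fixed points. These two points are its
\emph{poles}. It is \emph{irrational} if it has infinite order.

\begin{theo}\label{th.groups}
Let $2\leq r\leq\infty$, and let $G$ be an infinite subgroup of
$\diff^r_\omega(\SS^2)$ all of whose elements are pseudo-rotations. Then:

\smallskip
\noindent \emph{(i)} either $G$ preserves a pair of points, and has an abelian
subgroup of index at most two,

\smallskip
\noindent \emph{(ii)} or $G$ is conjugate, by an element of
$\diff^{r-1}_\omega(\SS^2)$, to a dense subgroup of $\SO(3)$.
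\end{theo}

We shall derive this from a more technical statement on groups without
hyperbolic periodic points (theorem~\ref{th.main}). The Anosov--Katok examples
show that no conjugacy can be expected in case (i). Groups of M\"obius
transformations show that the preservation of area cannot be dropped.

In the smooth case, the hypothesis on fixed points can be replaced by a much
weaker hypothesis on topological entropy. Recall that a group is
\emph{transitive} if every non-empty invariant open set is dense.

\begin{theo}\label{th.entropy}
Let $G$ be a subgroup of $\diff^\infty_\omega(\SS^2)$ all of whose elements
have zero entropy. Assume that $G$ is transitive, or that it contains an
irrational pseudo-rotation. Then either $G$ preserves a pair of points, or $G$
is conjugate in $\diff^\infty_\omega(\SS^2)$ to a dense subgroup of $\SO(3)$.
\end{theo}

The only pair of points preserved by an irrational pseudo-rotation is its pair
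of poles. So the following two statements are particular cases.

\begin{coro}\label{c.pair}
Let $f,g\in\diff^\infty_\omega(\SS^2)$. Assume that $f$ is an irrational
pseudo-rotation and that $g$ does not preserve its pair of poles. Then either
some word in $f$ and $g$ has positive entropy, or $f$ and $g$ are
simultaneously smoothly conjugate to rigid rotations.
\end{coro}

\begin{coro}\label{c.minimal}
A subgroup of $\diff^\infty_\omega(\SS^2)$ whose orbits are all dense either
contains an element of positive entropy, or is smoothly conjugate to a group
of rigid rotations.
\end{coro}

\bigskip

Three earlier works are close to these results. Franks and Handel
(\cite{FH2}) considered groups of pseudo-rotations, and showed that the
solvable ones are virtually abelian. Hurtado, Kocsard and Rodr\'iguez Hertz
(\cite{HKR}) proved that a finitely generated subgroup of
$\diff^\infty_\omega(\SS^2)$ whose elements have bounded order is finite.
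Dolgopyat and Krikorian (\cite{DK}) proved a local linearization theorem:
diffeomorphisms which are close, in a high $C^k$ norm, to generators of a dense
subgroup of $\SO(3)$ are simultaneously conjugate to rotations if their random
Lyapunov exponents vanish. In our statements no group of rotations is given in
advance; it has to be found.

The beginning of our proof follows \cite{HKR}: derivatives grow
subexponentially, so that $G$ can be conjugated to an almost conformal group.
These conjugacies may concentrate the area at a few points. The first new step
is to open up the resulting atoms, and to show that they occur only when $G$
is almost abelian. To pass to the limit we use the $C^0$ continuity of the
spectral norm, due to Seyfaddini (\cite{Sey1}), who applied it to a question of
B\'eguin, Crovisier and Le Roux on displaced discs (\cite{Sey2}). We obtain a
morphism $\rho:G\to\SO(3)$ which preserves this norm. The second new step is to
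prove that $\rho^{-1}$ is continuous for the $C^{r-1}$ topology. It combines a
pigeonhole argument (compare \cite{HKR}), a displacement inequality of the kind
used in \cite{AFLXZ,JS}, and iterated commutators as in \cite{Ghy} and in the
Solovay--Kitaev algorithm (\cite{DN}). Theorem~\ref{th.entropy} also relies on
the description of zero entropy diffeomorphisms by Franks and Handel
(\cite{FH1}).

Differentiability is used in both steps. We do not know whether a version of
theorem~\ref{th.groups} holds for homeomorphisms.

\section{Definitions and precise statement}

\subsection{Notations}

The sphere $\SS^2\subset\RR^3$ is identified with $\CC\cup\{\infty\}$, and
$\omega$ is its area, normalized to have total mass $1$. All homeomorphisms
preserve the orientation. We write $\|\cdot\|_k$ for the $C^k$ norm of maps
from $\SS^2$ to $\RR^3$, and $\lip(g)=\sup_x\|D_xg\|$. If $g$ preserves area,
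then $\lip(g^{-1})=\lip(g)\geq1$. The angle of $R\in\SO(3)$ is denoted by
$|R|\in[0,\pi]$. A homeomorphism $g$ \emph{displaces} a set $B$ if
$g(B)\cap B=\emptyset$.

\subsection{Pseudo-rotations}\label{ss.pseudo}

We shall use the following classical results.

\smallskip
\noindent\textbf{(P1)} (Brouwer) An area-preserving homeomorphism of an open
disc of finite area has a fixed point.

\smallskip
\noindent\textbf{(P2)} (Ker\'ekj\'art\'o, see \cite{Kol}) A finite group of
homeomorphisms of $\SS^2$ is topologically conjugate to a subgroup of $\SO(3)$.

\smallskip
\noindent\textbf{(P3)} (\cite{Fra}) Consider an open annulus of finite area,
with an angular coordinate taking values in $\RR/\ZZ$. Consider the group of
its homeomorphisms which preserve area and each end, and whose lifts have
bounded angular displacement. The mean of this displacement defines a morphism
to $\RR/\ZZ$, the \emph{mean rotation number}. Every element of its kernel has
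a fixed point.

\smallskip
\noindent\textbf{(P4)} (\cite{BCL}) An area-preserving homeomorphism of the
open annulus of finite area, isotopic to the identity and without periodic
point, has an irrational angle $\alpha$ with the following property. For every
$n$, there is a line joining the two ends whose iterates of order $0,\dots,n$
are pairwise disjoint, and are cyclically ordered as for the rotation of angle
$\alpha$.

\begin{lemma}\label{l.pseudo}
A pseudo-rotation $f\neq\id$ has no hyperbolic periodic point, and some iterate
of $f$ displaces a closed disc of area $1/6$.
\end{lemma}

\begin{proof}
A hyperbolic periodic point has index $-1$ for some iterate. An isolated fixed
point of an area-preserving diffeomorphism has index at most $1$ (\cite{Sim}).
So this iterate would have at least four fixed points, by the Lefschetz formula.

If $f$ has finite order, some iterate is conjugate to a rotation of angle
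$\beta\in[1/3,1/2]$, counted in turns. It displaces the open sectors of angle
$\beta$, and some of these have area at least $1/4$, since four of them cover
the complement of the poles. If $f$ is irrational, apply (P4) to the complement
of the poles. Choose $j>0$ such that $\beta=j\alpha$ lies in $]1/3,1/2[$ modulo
$1$, and take $n=5j$. The line $\ell$ given by (P4) and its image $f^j(\ell)$
bound an open disc $D$ which corresponds to the arc $]0,\beta[$, and $f^j$
displaces $D$. The five arcs $]i\beta,(i+1)\beta[$, $0\leq i\leq4$, cover the
circle. Hence five iterates of $D$ cover the annulus, and $\omega(D)\geq1/5$.
\end{proof}

\subsection{The spectral norm}

The spectral norm $\gamma$ is a conjugacy invariant norm on
$\diff^\infty_\omega(\SS^2)$, bounded above by Hofer's norm (\cite{Oh}). It
satisfies the energy-capacity inequality (see \cite{Ush}), and it is continuous
for the uniform topology (\cite{Sey1}). Therefore it extends by continuity to
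the uniform closure of $\diff^\infty_\omega(\SS^2)$, which is the group of all
area-preserving homeomorphisms (see \cite{Sey2}). We only need the following
properties of this extension, where $C_0$ is a constant.

\smallskip
\noindent\textbf{(S1)} The function $\gamma$ is continuous, and invariant under
conjugacy by area-preserving homeomorphisms.

\smallskip
\noindent\textbf{(S2)} If $g$ displaces a closed disc $B$, then
$\omega(B)\leq C_0\,\gamma(g)$.

\smallskip
\noindent\textbf{(S3)} For every $R\in\SO(3)$, one has $\gamma(R)\leq C_0|R|$.

\subsection{Precise statement of the theorem}

\begin{theo}\label{th.main}
Let $2\leq r\leq\infty$, and let $G$ be a finitely generated subgroup of
$\diff^r_\omega(\SS^2)$. Assume that no element of $G$ has a hyperbolic
periodic point. Then:

\smallskip
\noindent \emph{(i)} either for every $\delta>0$ there is a subgroup $H$ of
finite index such that no element of $[H,H]$ displaces a closed disc of area
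$\delta$,

\smallskip
\noindent \emph{(ii)} or $G$ is conjugate, by an element of
$\diff^{r-1}_\omega(\SS^2)$, to a dense subgroup of $\SO(3)$.
\end{theo}

Until the end of section~\ref{s.second}, $G$ satisfies the hypotheses of this
theorem. We fix a finite symmetric generating set, and we denote by $\ell(g)$
the corresponding word length.

\subsection{A basic property}

\begin{lemma}\label{l.growth}
For every $\epsilon>0$, the inequality $\lip(g)\leq e^{\epsilon\ell(g)}$ holds
for all but finitely many $g\in G$.
\end{lemma}

The argument comes from \cite{HKR}, and is recalled in
appendix~\ref{app.growth}.

\section{Proof of the main theorem: the group of rotations}\label{s.first}

\subsection{Structure of the proof}

Theorem~\ref{th.main} is the combination of two propositions. The first one is
proved in this section, and the second one in section~\ref{s.second}.

\begin{prop}\label{p.representation}
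One of the following holds.

\smallskip
\noindent \emph{(a)} For every $\delta>0$, there is a subgroup $H$ of finite
index such that $\gamma\leq\delta$ on $[H,H]$.

\smallskip
\noindent \emph{(b)} There is a morphism $\rho:G\to\SO(3)$ with dense image such
that $\gamma(g)=\gamma(\rho(g))$ for every $g\in G$.
\end{prop}

\begin{prop}\label{p.continuity}
In case \emph{(b)}, the morphism $\rho$ is injective. For every integer $k$
with $2\leq k\leq r$, the norm $\|g-\id\|_{k-1}$ tends to $0$ as $|\rho(g)|$
tends to $0$.
\end{prop}

\begin{proof}[Proof of theorem~\ref{th.main} assuming
propositions~\ref{p.representation} and~\ref{p.continuity}]
By (S2), case (a) gives conclusion (i). In case (b), the map $\rho^{-1}$ is a
continuous morphism from a dense subgroup of $\SO(3)$ to the Polish group
$\diff^{r-1}_\omega(\SS^2)$. A Polish group is complete for its two-sided
uniform structure, so $\rho^{-1}$ extends continuously to $\SO(3)$. A continuous
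action of a Lie group by $C^{r-1}$ diffeomorphisms is jointly of class $C^{r-1}$
(Bochner and Montgomery, see \cite[chapter V]{MZ}).

This action is not trivial, and $\SO(3)$ has no subgroup of dimension two. So
some orbit has dimension two. Being open and compact, this orbit is the whole
sphere. The stabilizers have dimension one, and are connected since $\SS^2$ is
simply connected. The orbit map is therefore an equivariant $C^{r-1}$
diffeomorphism from $\SO(3)/\SO(2)=\SS^2$ to $\SS^2$. It preserves $\omega$,
which is the only invariant probability measure on both sides. Composing it
with the antipodal map if necessary, we may assume that it preserves the
orientation.
\end{proof}

\subsection{Conformal models}

To avoid repeated extractions, all the limits in the remainder of this section
are taken along a fixed non-principal ultrafilter on $\NN$, and ``for large
$n$'' refers to this ultrafilter.

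A \emph{model} is a sequence $\phi=(\phi_n)$ of bi-Lipschitz homeomorphisms of
$\SS^2$, with no uniformity in $n$. Given a model, we write
$g_n=\phi_ng\phi_n^{-1}$ and $\mu_n=(\phi_n)_*\omega$. The weak limit $\nu$ of
$(\mu_n)$ is the \emph{limit measure}. An element $g$ \emph{converges} in the
model if $(g_n)$ converges uniformly to a homeomorphism; this homeomorphism then
preserves $\nu$. A subgroup \emph{vanishes} in the model if all its elements
converge to the identity. The model is \emph{conformal} if, for every $g\in G$,
the quasiconformal dilatation of $g_n$ tends to $1$. This property is preserved
when each $\phi_n$ is composed on the left with a M\"obius transformation.

We use two standard forms of the compactness of quasiconformal maps
(\cite[chapter 3]{AIM}). In both, the dilatation of $u_n$ tends to $1$.

\smallskip
\noindent\textbf{(Q1)} If the $u_n$ are homeomorphisms of $\SS^2$, then either
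they converge uniformly to a M\"obius transformation, or they \emph{collapse}:
there are points $a,b$, possibly equal, such that $u_n\to a$ locally uniformly on
$\SS^2\setminus\{b\}$.

\smallskip
\noindent\textbf{(Q2)} If the $u_n$ are embeddings of discs $\{|z|<R_n\}$ in
$\CC$, with $R_n\to\infty$, $u_n(0)=0$ and $\max_{|z|=1}|u_n(z)|=1$, then they
converge locally uniformly to a rotation about $0$.

\begin{lemma}\label{l.model}
There exists a conformal model.
\end{lemma}

\begin{proof}
Let $\epsilon>0$. For $v\in T_x\SS^2$ and $\xi\in T_x^*\SS^2$, set
$$
N_x(v)=\sup_{g\in G}e^{-\epsilon\ell(g)}\|D_xg(v)\|,\qquad
Q_x(\xi)=\int_{\{N_x\leq1\}}\xi(v)^2\,dv .
$$
By lemma~\ref{l.growth} only finitely many $g$ matter, so $N$ is a continuous
field of norms. A generator distorts $N$ by a factor at most $e^\epsilon$. Since
it preserves area, it distorts the positive definite quadratic form $Q$ by a
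factor at most $e^{4\epsilon}$. The generators are thus
$e^{3\epsilon}$-bi-Lipschitz for a smooth Riemannian metric close to the dual of
$Q$. Take $\epsilon=1/n$, and let $\phi_n$ be a conformal map from this metric
to the round one.
\end{proof}

\begin{lemma}\label{l.dichotomy}
There exists a conformal model in which one of the following holds.

\smallskip
\noindent \emph{(a)} A subgroup $H$ of finite index converges to an abelian
group of M\"obius transformations.

\smallskip
\noindent \emph{(b)} The group $G$ converges to a dense subgroup of $\SO(3)$.
\end{lemma}

\begin{proof}
After composition with M\"obius transformations, each $\mu_n$ has its centre of
mass at the origin of $\RR^3$ (\cite{Her}). The same is true of $\nu$. So its
atoms have mass at most $1/2$, and equality forces $\nu$ to consist of two
antipodal atoms.

Assume that $(g_n)$ collapses, with points $a$ and $b$. Since $g_n$ preserves
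$\mu_n$, which has full support, it cannot send a closed disc into its interior.
Hence $a=b$. Then $g_n$ sends the complement of a small neighbourhood of $a$
into this neighbourhood, so that $\nu(\{a\})\geq1/2$.

Suppose that $\nu$ does not consist of two antipodal atoms. Then no collapse
occurs, and $G$ converges to a group of M\"obius transformations preserving
$\nu$. The stabilizer of $\nu$ in the M\"obius group is compact, because a
collapsing sequence in it would give $\nu(\{a\})+\nu(\{b\})\geq1$. Composing the
model with a fixed M\"obius transformation, we may assume that this stabilizer
lies in $\SO(3)$. A subgroup of $\SO(3)$ is either dense or virtually abelian,
so we are done.

Suppose now that $\nu$ consists of two antipodal atoms, and consider the two
hemispheres centred at these points. If $g$ converges, its limit permutes the
atoms. If $(g_n)$ collapses, it sends a neighbourhood of one atom close to the
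other one. In all cases, up to a set whose $\mu_n$-measure tends to $0$, the map
$g_n$ preserves or exchanges the hemispheres. This defines a morphism from $G$
to $\ZZ/2\ZZ$. The elements of its kernel do not collapse, and their limits fix
both atoms. So (a) holds.
\end{proof}

\subsection{Proof of proposition~\ref{p.representation}}

In case (a) of lemma~\ref{l.dichotomy}, the group $[H,H]$ vanishes in the model.
This says nothing yet about $\gamma$, because a large part of the area may be
hidden in the atoms of $\nu$. The next lemma removes the large atoms, at the
cost of conformality. Its proof is postponed to section~\ref{ss.opening}.

\begin{lemma}[Opening lemma]\label{l.opening}
Let $m>0$. Let $\phi$ be a conformal model in which a subgroup $H$ converges to
an abelian group of M\"obius transformations, and let $p$ be an atom of $\nu$ of
mass $M>m$. Then there exist an arbitrarily small closed disc $V$ around $p$, a
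subgroup $H'$ of finite index in $H$, and bi-Lipschitz homeomorphisms $\psi_n$
supported in $V$, such that in the model $(\psi_n\phi_n)$:
\begin{itemize}
\item the group $[H',H']$ vanishes;
\item the limit measure has no atom of mass larger than $m$ in $V$.
\end{itemize}
\end{lemma}

The lemma can be applied to several atoms at once: one takes disjoint discs,
composes the maps $\psi_n$ and intersects the subgroups. Indeed, an element of
$[H,H]$ converges to the identity in $\phi$, so the modifications made in
different discs do not interact.

We also need a lemma on measures, which is proved in
appendix~\ref{app.measures}.

\begin{lemma}\label{l.measures}
\emph{(1)} For every $\epsilon>0$, there is a weakly open neighbourhood
$\mathcal U$ of $\omega$ such that every probability measure in $\mathcal U$
which is equivalent to $\omega$ is sent to $\omega$ by a homeomorphism
$\epsilon$-close to the identity.

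\emph{(2)} For every neighbourhood $\mathcal U$ of $\omega$, there is $m>0$ such
that every probability measure without atom of mass larger than $m$ is sent
into $\mathcal U$ by some diffeomorphism.
\end{lemma}

\begin{proof}[Proof of proposition~\ref{p.representation}]
Consider the model given by lemma~\ref{l.dichotomy}. In case (b), let $\rho(g)$
be the limit of $g$. The measure $\nu$ is invariant under a dense subgroup of
$\SO(3)$, so $\nu=\omega$. By lemma~\ref{l.measures}, there are homeomorphisms
$\eta_n\to\id$ such that $\Theta_n=\eta_n\phi_n$ preserves $\omega$. Then
$\Theta_ng\Theta_n^{-1}\to\rho(g)$, and (S1) gives $\gamma(g)=\gamma(\rho(g))$.

In case (a), let $\delta>0$. By (S1), there is $\epsilon>0$ such that
$\gamma\leq\delta$ on the area-preserving homeomorphisms which are
$3\epsilon$-close to the identity. Lemma~\ref{l.measures} provides $\mathcal U$,
and then $m$. Open all the atoms of $\nu$ of mass larger than $m$, and compose
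the resulting model with the fixed diffeomorphism given by item (2). We get a
model $\phi'$ whose limit measure lies in $\mathcal U$, and a subgroup $H'$ of
finite index such that $[H',H']$ vanishes in $\phi'$. For large $n$, item (1)
gives $\eta_n$, $\epsilon$-close to the identity, such that
$\Theta_n=\eta_n\phi'_n$ preserves $\omega$. If $h\in[H',H']$, then
$\Theta_nh\Theta_n^{-1}$ is $3\epsilon$-close to the identity for large $n$.
Hence $\gamma(h)\leq\delta$.
\end{proof}

\subsection{Proof of the opening lemma}\label{ss.opening}

We argue by induction on the integer part of $4M/m$. So we may use the lemma,
in any conformal model, for atoms of mass at most $M-m/4$.

The limit of $H$ permutes the finitely many atoms of mass $M$. Passing to a
subgroup of finite index and rotating the sphere, we assume that it fixes $p$
and that $p=0\in\CC$. We write $B(c,t)$ for closed Euclidean discs. Choose
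$V=B(0,3d)$, as small as desired, with $\nu(\partial V)=0$ and $\nu(V)<M+m/4$.
Let $B_n=B(c_n,r_n)$ be a disc of minimal radius among the discs included in
$V$ whose $\mu_n$-measure is at least $M-m/4$. Then $r_n>0$, $r_n\to0$ and
$c_n\to0$.

For $h\in H$ and $t>0$, let
$\lambda_n(t)=t^{-1}\max_{|z-c_n|=t}|h_n(z)-h_n(c_n)|$. By (Q2), for every
sequence $t_n\to0$,
\begin{equation}\label{e.shape}
z\mapsto\frac{h_n(c_n+t_nz)-h_n(c_n)}{t_n\lambda_n(t_n)}
\quad\mbox{converges locally uniformly to a rotation.}
\end{equation}

\medskip
\noindent\textit{Step 1. In the conformal model $\phi'_n=(\phi_n-c_n)/r_n$, the
group $H$ converges to an abelian group of isometries of $\CC$.}

\smallskip
\noindent For large $n$, the sets $B_n$ and $h_n(B_n)$ lie in $V$ and have
measure at least $M-m/4$. Since $2(M-m/4)>M+m/4$, they meet. If
$\lim\lambda_n(r_n)<1$, then $h_n(B_n)$ is included in a disc close to $0$ of
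radius less than $r_n$, against the choice of $r_n$. If
$\lim\lambda_n(r_n)=\infty$, then $B_n$ is negligible in size compared with the
set $h_n(B_n)$ that it meets. By \eqref{e.shape}, the diameter of $h_n^{-1}(B_n)$
is then $o(r_n)$, and we get the same contradiction. Thus $\lambda_n(r_n)$ has a
limit in $[1,\infty[$. As the two sets meet,
\begin{equation}\label{e.centre}
|h_n(c_n)-c_n|=O(r_n).
\end{equation}
So $h$ converges in $\phi'$ to a map $z\mapsto az+b$ with $|a|\geq1$. The same is
true of $h^{-1}$, so $|a|=1$.

Let $\nu'$ be the limit measure of $\phi'$. Its restriction to $\CC$ is finite,
non-zero and invariant. So the limit group contains no non-trivial translation,
and therefore it is abelian.

\medskip
\noindent\textit{Step 2. Let $h\in[H,H]$, and let $z_n\in V$ satisfy
$|z_n-c_n|/r_n\to\infty$. Then}
\begin{equation}\label{e.neck}
\frac{h_n(z_n)-c_n}{z_n-c_n}\longrightarrow1.
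\end{equation}
Let $t_n=|z_n-c_n|$. If $\lim t_n>0$, this holds because $[H,H]$ vanishes in
$\phi$. Assume that $t_n\to0$, and consider first any element $h$ of $H$. By
\eqref{e.shape} and \eqref{e.centre}, the image of $B(c_n,t_n)$ under $h_n$ is
almost a round disc, of radius $t_n\lambda_n(t_n)$, whose centre is at distance
$o(t_n)$ from $c_n$. These two discs have the same measure, so neither is
included in the interior of the other. Hence $\lambda_n(t_n)\to1$. Thus, in the
model $(\phi_n-c_n)/t_n$, the group $H$ converges to a group of rotations about
$0$. So $[H,H]$ vanishes in this model, which gives \eqref{e.neck}.

\medskip
\noindent\textit{Step 3. Construction of $\psi_n$.}

\smallskip
\noindent The atoms of $\nu'$ in $\CC$ have mass at most $M-m/4$, since otherwise
a disc of radius $r_n/2$ would have been admissible. Open those of mass larger
than $m$, if there are any, by the induction hypothesis. We get a subgroup $H'$
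of finite index, a number $R\geq2$, and homeomorphisms $\chi_n$ supported in
$B(0,R-1)$. In the model $(\chi_n\phi'_n)$, the group $[H',H']$ vanishes and the
limit measure has no atom of mass larger than $m$ in $\CC$.

Let $\sigma_n$ be the homeomorphism which preserves each ray issued from $c_n$,
is a homothety from $B(c_n,Rr_n)$ onto $B(c_n,d)$, is the identity outside
$B(c_n,2d)$, and is affine in the variable $\log|z-c_n|$ in between. For large
$n$, it is $1$-Lipschitz in the coordinate $\log(z-c_n)$. Define
$$
\psi_n(c_n+r_nz)=\sigma_n\big(c_n+r_n\chi_n(z)\big).
$$
For large $n$, this map is supported in $V$.

On $B(c_n,d)$, the model $(\psi_n\phi_n)$ coincides with $(\chi_n\phi'_n)$ up to
the similarity $z\mapsto c_n+dz/R$, whose ratio is fixed. So its limit measure
has no atom of mass larger than $m$ in the interior of $B(0,d)$. This open disc
has limit measure at least $M-m/4$, so the rest of $V$ has limit measure at most
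$m/2$. This proves the second item.

Finally, let $h\in[H',H']$ and let $(z_n)$ be any sequence of points. We have to
check that the distance between $\psi_n(z_n)$ and $\psi_n(h_n(z_n))$ tends to
$0$. There are three cases.
\begin{itemize}
\item If $z_n\notin V$, then $\psi_n$ fixes both points for large $n$, and $h$
converges to the identity in $\phi$.
\item If $|z_n-c_n|/r_n$ is bounded, we use that $h$ converges to the identity
in $(\chi_n\phi'_n)$, and that the maps $z\mapsto\sigma_n(c_n+r_nz)$ are
uniformly Lipschitz on bounded sets.
\item Otherwise, $\psi_n$ coincides with $\sigma_n$ at both points. We conclude
by \eqref{e.neck}, since $\sigma_n$ is $1$-Lipschitz in the logarithmic
coordinate.
\end{itemize}
This completes the proof of lemma~\ref{l.opening}.\qed

\section{Proof of the main theorem: the conjugacy}\label{s.second}

In this section we prove proposition~\ref{p.continuity}. The idea is that a word
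whose angle is very small, compared with its length and its derivatives, is
close to the identity. The pigeonhole principle gives one such word, and
commutators then give such words with smaller and smaller angles. Every element
of small angle is a convergent product of these words.

We fix $k$. The letter $C$ denotes constants which depend only on $k$, on the
generators and on $\rho$.

\subsection{An estimate for words}

A \emph{word} is a word in the generators; we use the same letter for the
element that it represents. The \emph{cost} $\kappa(w)$ is the maximum of the
length of $w$ and of the numbers $\lip(u)$, where $u$ ranges over the prefixes
of $w$, including $w$ itself.

\begin{lemma}\label{l.word}
For every $g\in G$ and every word $w$,
\begin{align}
\|g-\id\|_0&\leq C\lip(g)\,|\rho(g)|^{1/2},\label{e.C0}\\
\|w-\id\|_{k-1}&\leq C\kappa(w)^{5k}\,|\rho(w)|^{1/(2k)}.\label{e.Ck}
\end{align}
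In particular, $\rho$ is injective.
\end{lemma}

\begin{proof}
If $g$ moves a point by a distance $d>0$, it displaces the closed disc of radius
$d/(3\lip(g))$ around this point. By (S2) and (S3), the area of this disc is at
most $C_0\gamma(g)=C_0\gamma(\rho(g))\leq C_0^2|\rho(g)|$. This is \eqref{e.C0}.

Let $L$ be the length of $w$. Every subword has the form $u^{-1}u'$ for two
prefixes, so its Lipschitz constant is at most $\kappa(w)^2$. Read the letters
in a finite atlas and differentiate $w$ at most $k$ times. The chain rule gives
a sum of at most $CL^{k-1}$ terms. Each term is a product of at most $k-1$
higher derivatives of letters and of at most $2k-1$ first derivatives of
subwords. Hence $\|w\|_k\leq C\kappa(w)^{5k}$. Now \eqref{e.Ck} follows from
\eqref{e.C0} and from the interpolation inequality
$\|u\|_{k-1}\leq C\|u\|_0^{1/k}\|u\|_k^{1-1/k}$.
\end{proof}

\subsection{Small elements at all scales}

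Since $\rho(G)$ is dense, there is a finite set $F$ of words, containing the
empty word, with the following property: for all $x,y\in\SS^2$, some $f\in F$ is
such that the angle between $\rho(f)x$ and $y$ is at most $1/10$. For a word
$w$, let $F(w)=\{fwf^{-1}\mid f\in F\}$. The elements of $F(w)$ have the same
angle as $w$, and their cost is at most $C\kappa(w)$. The oriented axes of their
images under $\rho$ come within $1/10$ of every direction.

\begin{lemma}\label{l.scales}
There are words $(a_j)_{j\geq0}$ and a number $\Lambda$ such that the angles
$\theta_j=|\rho(a_j)|$ are positive and satisfy
$2\leq\theta_j/\theta_{j+1}\leq\Lambda$, and such that
$$\|b-\id\|_{k-1}\leq2^{-j}\quad\mbox{for every }b\in F(a_j).$$
\end{lemma}

\begin{proof}
The dense subgroup $\rho(G)$ contains a free group of rank two (\cite{Tit}). So,
for some $c>0$ and every large $L$, the words of length at most $L$ have at
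least $e^{cL}$ distinct images in $\SO(3)$. Two of these images are at distance
at most $Ce^{-cL/3}$. This gives a word $a_0$ of length at most $2L$ with
$0<\theta_0\leq Ce^{-cL/3}$. On the other hand, $\kappa(a_0)=e^{o(L)}$ by
lemma~\ref{l.growth}. Hence
$$\xi=\kappa(a_0)^{5k}\,\theta_0^{1/(2k)}$$
is as small as we wish when $L$ is large.

Define $a_{j+1}=a_jb_ja_j^{-1}b_j^{-1}$, where $b_j\in F(a_0)$ is chosen so that
the axes of $\rho(a_j)$ and $\rho(b_j)$ are perpendicular up to $1/10$. The angle
of the commutator of two such small rotations is comparable to the product of
their angles:
$$C^{-1}\theta_0\theta_j\leq\theta_{j+1}\leq C\theta_0\theta_j.$$
For large $L$ this gives the statement on angles, with $\Lambda=C/\theta_0$.

A prefix of $w^{-1}$ represents $w^{-1}u$ for some prefix $u$ of $w$. Therefore,
if $\lip(a_j)\leq2$ and $\lip(b_j)\leq2$, then
$\kappa(a_{j+1})\leq16\max(\kappa(a_j),\kappa(b_j))$. Assume that all the elements
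of $F(a_0),\dots,F(a_{j-1})$ are $2$-Lipschitz. Then every $b\in F(a_j)$ has cost
at most $C^{j+1}\kappa(a_0)$, and \eqref{e.Ck} gives
$$
\|b-\id\|_{k-1}\leq C\big(C^{j+1}\kappa(a_0)\big)^{5k}
(C\theta_0)^{(j+1)/(2k)}\leq(C_1\xi)^{j+1},
$$
where $C_1$ does not depend on $j$ or $L$. If $L$ is large enough, this bound is
at most $2^{-j}$ for every $j$. Since $k\geq2$, it also implies $\lip(b)\leq2$,
and the induction goes on.
\end{proof}

\subsection{Proof of proposition~\ref{p.continuity}}

Let $J$ be a large integer, and let $g\in G$ satisfy $0<|\rho(g)|<\theta_J$. Let
$j>J$ be such that $\theta_j\leq|\rho(g)|<\theta_{j-1}$. Choose $b\in F(a_j)$ such
that the oriented axes of $\rho(b)$ and $\rho(g)$ make an angle at most $1/10$.
The exponential map of $\SO(3)$ is $1$-Lipschitz, so
$$
|\rho(b^{-1}g)|\leq\big(|\rho(g)|-\theta_j\big)+\theta_j/10
\leq|\rho(g)|-\theta_j/2 .
$$
Repeat this operation with $b^{-1}g$ in place of $g$, and so on, stopping if the
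identity is reached. Each index $j$ is used at most $2\Lambda$ times. We obtain
elements $b^{(1)},b^{(2)},\dots$ with
$$\sum_i\|b^{(i)}-\id\|_{k-1}\leq2\Lambda\,2^{-J},$$
such that the products $p_n=b^{(1)}\cdots b^{(n)}$ either reach $g$ or satisfy
$|\rho(p_n^{-1}g)|\to0$.

As long as $\|p-\id\|_{k-1}\leq1$, one has
$\|bp-p\|_{k-1}=\|(b-\id)\circ p\|_{k-1}\leq C\|b-\id\|_{k-1}$. Building $p_n$
from right to left, we deduce that, for $J$ large and every $n$,
\begin{equation}\label{e.product}
\|p_n-\id\|_{k-1}\leq C\Lambda\,2^{-J}.
\end{equation}
In particular, $\lip(p_n^{-1}g)\leq2\lip(g)$ for every $n$. By \eqref{e.C0}, the
sequence $(p_n^{-1}g)$ tends uniformly to the identity, and so $(p_n)$ tends
uniformly to $g$. Since $g$ is of class $C^k$, the bound \eqref{e.product} passes
to the limit: $\|g-\id\|_{k-1}\leq C\Lambda2^{-J}$. This bound does not depend on
$g$, and the proposition is proved.\qed

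\section{Groups of pseudo-rotations: proof of theorem~\ref{th.groups}}

Let $G$ be as in theorem~\ref{th.groups}. By lemma~\ref{l.pseudo},
theorem~\ref{th.main} applies to every finitely generated subgroup of $G$. In
case (i) of that theorem, take $\delta=1/6$; then lemma~\ref{l.pseudo} shows that
$[H,H]$ is trivial. Thus every finitely generated subgroup of $G$ is virtually
abelian or is conjugate to a dense subgroup of $\SO(3)$.

\medskip
\noindent\emph{First case.} Some finitely generated subgroup $G_0$ is conjugate
to a dense subgroup of $\SO(3)$. Its uniform closure $K$ is isomorphic to
$\SO(3)$. For $g\in G$, the group generated by $G_0$ and $g$ is not virtually
abelian, so its closure is also isomorphic to $\SO(3)$. This closure contains
$K$, hence is equal to $K$. Thus $G\subset K$, and the conjugacy found for $G_0$
works for $G$.

\medskip
\noindent\emph{Second case.} Every finitely generated subgroup is virtually
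abelian. Suppose that $G$ contains an element $f$ of infinite order, and let
$g\in G$. For some $n\geq1$, the elements $f^n$ and $gf^ng^{-1}$ commute. The
second one then preserves the pair of poles of $f$, so it has the same poles.
Hence $g$ preserves this pair.

Otherwise, $G$ is an infinite locally finite group. By (P2), it contains an
element $f$ of order larger than $5$. Every finite subgroup containing $f$ is
cyclic or dihedral, and preserves the pair of poles of $f$.

In both situations $G$ preserves a pair of points. Let $H$ be the subgroup of
index at most two which fixes each of them. Its elements are of class $C^1$ at
these points, so their lifts have bounded angular displacement on the
complementary annulus. By (P3), every commutator of $H$ has a third fixed point,
and so is trivial.\qed

\section{Groups without entropy: proof of theorem~\ref{th.entropy}}

In this section, $G$ is a subgroup of $\diff^\infty_\omega(\SS^2)$ all of whose
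elements have zero entropy. We say that $g\in G$ is \emph{twisting} if $g\neq\id$
and $g$ has at least three fixed points. We shall see that a twisting element
cuts the sphere into pairs of discs, and that no element of $G$ can make such a
pair cross itself.

\subsection{Cuts}

Let us first recall the result of Franks and Handel that we need; see also
\cite[theorem A]{LT} for the continuity of the translation number.

\begin{theo}[{\cite[theorems 1.2, 1.4 and 1.5]{FH1}}]\label{th.FH}
Let $g$ be twisting. There is a $g$-invariant open annulus $U$, on which $g$ is
isotopic to the identity, and a compactification of $U$ into a closed annulus to
which $g$ extends, with the following properties. The translation number $\tau$
of a lift of $g$ is defined at every point of the closed annulus. It is
continuous and not constant. Every component of a level set of $\tau$ which is
disjoint from the boundary separates the two boundary circles.
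\end{theo}

Let $X_-$ and $X_+$ be the components of $\SS^2\setminus U$. The function $\tau$
takes constant values $\tau_-$ and $\tau_+$ on the boundary circles. We extend it
by these values on $X_-$ and $X_+$, and get a continuous $g$-invariant function
on $\SS^2$. Replacing $g$ by $g^{-1}$ if necessary, we choose an open interval
$I\subset\tau(\SS^2)$ which lies above $\tau_-$ and does not contain $\tau_+$.

For $t\in I$, let $D_t$ be the component of $\SS^2\setminus\tau^{-1}(t)$ which
contains $X_-$. It is $g$-invariant, $\tau=t$ on its boundary, and
$\ov{D_s}\subset D_t$ for $s<t$. Every component of $\SS^2\setminus D_t$ contains
a component of $\tau^{-1}(t)$. The latter separates $X_+$ from $D_t$, so the
former contains $X_+$. Thus $\SS^2\setminus D_t$ is connected.

The function $t\mapsto\omega(D_t)$ is strictly increasing. We say that $t$ is
\emph{good} if this function is continuous at $t$, if $\omega(D_t)$ is
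irrational, and if $t\notin\ZZ$. All but countably many $t\in I$ are good. For a
good $t$, consider the disjoint connected open sets
$$
D=\bigcup_{s<t}D_s,\qquad E=\bigcup_{s>t}\big(\SS^2\setminus D_s\big).
$$
Their areas are irrational and add up to $1$, so $\ov D\cup\ov E=\SS^2$. We call
$(D,E)$ a \emph{cut}. The sets $\wh D=\SS^2\setminus\ov E$ and
$\wh E=\SS^2\setminus\ov D$ are disjoint, and are the interiors of $\ov D$ and
$\ov E$. They are connected with connected complement, so they are open discs.
We call them the \emph{discs of the cut}. They coincide with $D$ and $E$ up to
sets of zero area, and each of them is determined by its class modulo such sets.

\subsection{Cuts do not cross}

\begin{lemma}\label{l.cross}
Let $(D,E)$ be a cut and $h\in G$. Then one of the four sets $D\cap hD$,
$D\cap hE$, $E\cap hD$, $E\cap hE$ is empty.
\end{lemma}

\begin{proof}
Assume the contrary. Choose smooth arcs $\sigma_1\subset hD$ and
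$\sigma_2\subset hE$ joining $D$ to $E$, and arcs $\sigma'_1\subset D$ and
$\sigma'_2\subset E$ joining $hD$ to $hE$. Prolong each $\sigma_i$ to $X_-$ by a
path in $D$, and to $X_+$ by a path in $E$. Prolong each $\sigma'_i$ in the same
way to $hX_-$ and $hX_+$. For $s<t<s'$ close to $t$, all the compact sets that
we have chosen in $D$ lie in $D_s$, those chosen in $E$ are disjoint from
$\ov{D_{s'}}$, and the same is true for $hD$ and $hE$. Let
$A=\ov{D_{s'}}\setminus D_s$. This is a compact $g$-invariant subset of $U$.

The \emph{winding} of a path in $U$ is the variation of the angular coordinate
between the ends of a lift. The prolongation of $\sigma_i$ crosses $U$, and meets
$A$ only along $\sigma_i$. Hence there is a constant $W$ such that every path in
$A$ with winding larger than $W$ in absolute value meets both $\sigma_1$ and
$\sigma_2$.

A \emph{traverse of $A$} is a path in $A$ which joins $\partial D_s$ to
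$\partial D_{s'}$ and avoids $\sigma_1$. Traverses of $hA$ are defined in the same
way, using $\sigma'_1$. The winding of a traverse of $A$ is bounded by $W$. All
the invariant measures on $\partial D_s$ have translation number $s$, so the
averages which define $\tau$ converge uniformly on this set, and likewise on
$\partial D_{s'}$. Therefore the image of a traverse of $A$ under $g^N$ is a path
in $A$ with winding $N(s'-s)+o(N)$, uniformly in the traverse.

For large $N$, this path has two disjoint subpaths which join $\sigma_1$ to
$\sigma_2$. Each of them goes from $hD_s$ to the complement of $h\ov{D_{s'}}$, so
has a subpath in $hA$ joining $h\partial D_s$ to $h\partial D_{s'}$. This subpath
lies in $A$, so it avoids $\sigma'_1\subset D_s$, and it is a traverse of $hA$.
Symmetrically, the image of a traverse of $hA$ under $hg^Nh^{-1}$ has two
disjoint subpaths which are traverses of $A$.

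Let $w=hg^Nh^{-1}g^N$. The arc $\sigma_2$ contains a traverse of $A$, so
$w^n(\sigma_2)$ contains $4^n$ disjoint traverses. Their lengths are bounded below
by the distance between $\partial D_s$ and $\partial D_{s'}$. By Yomdin's theorem
(\cite{Yom}), the entropy of a $C^\infty$ map is at least the exponential growth
rate of the length of any smooth arc. So $w$ has positive entropy, which is a
contradiction.
\end{proof}

\begin{lemma}\label{l.finite}
Let $\Delta$ be the disc of smaller area of a cut. For every $h\in G$, the disc
$h\Delta$ is equal to $\Delta$ or disjoint from $\Delta$. In particular, $\Delta$
has a finite orbit.
\end{lemma}

\begin{proof}
Let $\Delta^*$ be the other disc. Its area is larger than $1/2$, so it meets
$h\Delta^*$. If $\Delta$ meets $h\Delta$, then lemma~\ref{l.cross} shows that
$\Delta\cap h\Delta^*$ or $\Delta^*\cap h\Delta$ has zero area. Since $\Delta$ and
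$h\Delta$ have the same area, they coincide up to a set of zero area. Hence they
are equal.
\end{proof}

\subsection{Proof of the theorem}

Under either hypothesis of theorem~\ref{th.entropy}, the group $G$ is infinite.
Every element of $G$ has at least two fixed points, by the index argument of
lemma~\ref{l.pseudo}. So if $G$ has no twisting element, it consists of
pseudo-rotations, and theorem~\ref{th.groups} applies. We now assume that $G$ has
a twisting element.

Let $\Delta$ be the smaller disc of a cut. By lemma~\ref{l.finite}, the union of
the images of $\ov\Delta$ is a closed invariant set with non-empty interior. Its
area is an integer multiple of the irrational number $\omega(\Delta)$, so it is
not the whole sphere. Thus $G$ is not transitive, and by hypothesis it contains an
irrational pseudo-rotation $f$. We shall prove that $G$ preserves the pair of
poles of $f$.

Each image of $\Delta$ is invariant under a power of $f$. By (P1), it contains a
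pole of $f$. So the orbit of $\Delta$ has at most two elements. Let $H$ be the
subgroup generated by the squares of the elements of $G$. We have just seen that
$H$ preserves both discs of every cut of every twisting element. We claim that
$H$ is abelian.

Consider a twisting element and two good values $s<s'$, with cuts $(D,E)$ and
$(D',E')$. The set $\mathcal A=\wh E\cap\wh{D'}$ is the complement of two disjoint
non-separating continua. It is an open annulus, essential and relatively compact
in $U$. The group $H$ preserves $\mathcal A$ and each of its ends. It also
preserves a larger annulus of the same kind which contains $\ov{\mathcal A}$. So
the lifts of its elements have bounded displacement on $\mathcal A$, for the
angular coordinate of $U$. By (P3), every $c\in[H,H]$ has mean rotation number
zero on $\mathcal A$, and has a fixed point there. By (P1), it also has fixed
points in $\wh D$ and in $\wh{E'}$.

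Suppose that $c\neq\id$. Then $c$ is twisting, and we may apply the previous
paragraph to the cuts of $c$ itself. Fix a good value $t$ for $c$, with cut
$(D,E)$, and let good values $s<t<s'$ tend to $t$. The corresponding annuli
$\mathcal A$ lie in smaller and smaller neighbourhoods of
$\SS^2\setminus(D\cup E)=\partial D\cup\partial E$. Every point of this set is a
limit of points of $\partial D_u$ with $u\to t$, so $\tau=t$ on it. By Birkhoff's
theorem, the mean rotation number of $c$ on $\mathcal A$ is, up to sign, the mean
of $\tau$ over $\mathcal A$ modulo $1$. This mean tends to $t\notin\ZZ$, whereas
the mean rotation number is zero. This contradiction proves the claim.

Finally, let $h\in G$. The irrational pseudo-rotations $f^2$ and $hf^2h^{-1}$
belong to $H$, so they commute, and so they have the same poles. Hence $h$
preserves the pair of poles of $f$.\qed

\appendix

\section{Growth of derivatives: proof of lemma~\ref{l.growth}}\label{app.growth}

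Let $s_1,\dots,s_q$ be the generators. Choose a smooth diffeomorphism $\sigma$
of a closed surface $\Sigma$ with a horseshoe $K$ conjugate to the full shift on
$q$ symbols. Choose it so that the $q$ basic cylinders lie in the interiors of
disjoint closed discs $\Sigma_1,\dots,\Sigma_q$. Each $s_i$ is isotopic to the
identity. So there is a $C^2$ family $(f_y)_{y\in\Sigma}$ of diffeomorphisms of
$\SS^2$ with $f_y=s_i$ for $y\in\Sigma_i$. Consider the $C^2$ diffeomorphism
$$\Phi(y,x)=(\sigma(y),f_y(x))$$
of $\Sigma\times\SS^2$. Along the orbits which stay over the interiors of the
discs $\Sigma_i$, its derivative is block diagonal, and the second block is the
derivative of a word. Every word occurs over $K$.

Assume that the lemma fails. Then the maximal norm of the second block of
$D\Phi^n$ on $K\times\SS^2$ grows exponentially. By the variational principle for
subadditive sequences (\cite{Sch}), some ergodic measure on $K\times\SS^2$ has a
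positive Lyapunov exponent in the direction of $\SS^2$. The other exponent in this
direction is its opposite, since the generators preserve area. The two exponents
in the direction of $\Sigma$ are non-zero. So the measure is hyperbolic. By
Katok's closing lemma (\cite{Kat}), $\Phi$ has a hyperbolic periodic orbit in any
given neighbourhood of $K\times\SS^2$. The word read along such an orbit is an
element of $G$ with a hyperbolic fixed point. This contradicts the
hypothesis.\qed

\section{Measures on the sphere: proof of lemma~\ref{l.measures}}
\label{app.measures}

Item (1) is contained in Fathi's parametrized version of the Oxtoby--Ulam theorem
(\cite[section 3]{Fat}). It states that, among the probability measures $\mu$
having the same null sets as $\omega$, a homeomorphism sending $\omega$ to $\mu$
can be chosen to depend continuously on $\mu$ for the weak topology. One
normalizes this choice so that it is the identity for $\mu=\omega$.

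Let us prove item (2). There are disjoint small open discs $O_1,\dots,O_N$ and
$m>0$ such that $\mathcal U$ contains every probability measure which gives mass
at least $1/N-3m$ to each $O_i$. Let $\nu$ have no atom of mass larger than $m$.
Choose a triangulation whose edges have $\nu$-measure zero, and which is so fine
that every triangle has measure at most $2m$. Divide the triangles into $N$
families, each of total measure at least $1/N-2m$. In the interior of each
triangle choose a smooth closed disc, so that the complement of all these discs
has measure at most $m$. Some diffeomorphism sends the discs of the $i$-th family
into $O_i$, for every $i$. It sends $\nu$ into $\mathcal U$.\qed

\begin{thebibliography}{99}

\bibitem{AK} Anosov, Dmitry and Katok, Anatole.
New examples in smooth ergodic theory. Ergodic diffeomorphisms.
\textit{Trans. Moscow Math. Soc.} \textbf{23} (1970).

\bibitem{AIM} Astala, Kari; Iwaniec, Tadeusz and Martin, Gaven.
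\textit{Elliptic partial differential equations and quasiconformal mappings in
the plane.} Princeton University Press, 2009.

\bibitem{AFLXZ} Avila, Artur; Fayad, Bassam; Le Calvez, Patrice; Xu, Disheng and
Zhang, Zhiyuan. On mixing diffeomorphisms of the disc.
\textit{Invent. Math.} \textbf{220} (2020), 673--714.

\bibitem{BCL} B\'eguin, Fran\c cois; Crovisier, Sylvain and Le Roux,
Fr\'ed\'eric. Pseudo-rotations of the open annulus.
\textit{Bull. Braz. Math. Soc.} \textbf{37} (2006), 275--306.

\bibitem{BCLP} B\'eguin, F.; Crovisier, S.; Le Roux, F. and Patou, A.
Pseudo-rotations of the closed annulus: variation on a theorem of J.\,Kwapisz.
\textit{Nonlinearity} \textbf{17} (2004), 1427--1453.

\bibitem{Bra} Bramham, Barney.
Periodic approximations of irrational pseudo-rotations using pseudoholomorphic
curves. \textit{Ann. of Math.} (2) \textbf{181} (2015), 1033--1086.

\bibitem{BZ} Bramham, Barney and Zhang, Zhiyuan.
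On pseudo-rotations of the annulus with generic rotation number.
arXiv:2301.04486.

\bibitem{DN} Dawson, Christopher and Nielsen, Michael.
The Solovay--Kitaev algorithm.
\textit{Quantum Inf. Comput.} \textbf{6} (2006), 81--95.

\bibitem{DK} Dolgopyat, Dmitry and Krikorian, Rapha\"el.
On simultaneous linearization of diffeomorphisms of the sphere.
\textit{Duke Math. J.} \textbf{136} (2007), 475--505.

\bibitem{Fat} Fathi, Albert.
Structure of the group of homeomorphisms preserving a good measure on a compact
manifold. \textit{Ann. Sci. \'Ecole Norm. Sup.} (4) \textbf{13} (1980), 45--93.

\bibitem{Fra} Franks, John.
Area preserving homeomorphisms of open surfaces of genus zero.
\textit{New York J. Math.} \textbf{2} (1996), 1--19.

\bibitem{FH1} Franks, John and Handel, Michael.
Entropy zero area preserving diffeomorphisms of $S^2$.
\textit{Geom. Topol.} \textbf{16} (2012), 2187--2284.

\bibitem{FH2} Franks, John and Handel, Michael.
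Some virtually abelian subgroups of the group of analytic symplectic
diffeomorphisms of a surface. \textit{J. Mod. Dyn.} \textbf{7} (2013), 369--394.

\bibitem{Ghy} Ghys, \'Etienne.
Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e.
\textit{Bol. Soc. Brasil. Mat.} \textbf{24} (1993), 137--178.

\bibitem{Her} Hersch, Joseph.
Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes.
\textit{C. R. Acad. Sci. Paris} \textbf{270} (1970), A1645--A1648.

\bibitem{HKR} Hurtado, Sebastian; Kocsard, Alejandro and Rodr\'iguez Hertz,
Federico. The Burnside problem for $\mathrm{Diff}_\omega(\SS^2)$.
\textit{Duke Math. J.} \textbf{169} (2020), 3261--3290.

\bibitem{JS} Joksimovi\'c, Du\v san and Seyfaddini, Sobhan.
A H\"older-type inequality for the $C^0$ distance and Anosov--Katok
pseudo-rotations. \textit{Int. Math. Res. Not.} (2024).

\bibitem{Kat} Katok, Anatole.
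Lyapunov exponents, entropy and periodic orbits for diffeomorphisms.
\textit{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{51} (1980), 137--173.

\bibitem{Kol} Kolev, Boris.
Sous-groupes compacts d'hom\'eomorphismes de la sph\`ere.
\textit{Enseign. Math.} (2) \textbf{52} (2006), 193--214.

\bibitem{Kwa} Kwapisz, Jaroslaw.
Combinatorics of torus diffeomorphisms.
\textit{Ergodic Theory Dynam. Systems} \textbf{23} (2003), 559--586.

\bibitem{LT} Le Calvez, Patrice and Tal, Fabio.
Topological horseshoes for surface homeomorphisms.
\textit{Duke Math. J.} \textbf{171} (2022), 2519--2626.

\bibitem{LWY} Liu, Ziran; Wang, Jian and Yu, Peizheng.
Non-rigid disk pseudo-rotations in $C^1$ and $C^{1,\beta}$. arXiv:2610.09986.

\bibitem{MZ} Montgomery, Deane and Zippin, Leo.
\textit{Topological transformation groups.} Interscience, 1955.

\bibitem{Oh} Oh, Yong-Geun.
Spectral invariants, analysis of the Floer moduli space, and geometry of the
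Hamiltonian diffeomorphism group.
\textit{Duke Math. J.} \textbf{130} (2005), 199--295.

\bibitem{Sch} Schreiber, Sebastian.
On growth rates of subadditive functions for semiflows.
\textit{J. Differential Equations} \textbf{148} (1998), 334--350.

\bibitem{Sey1} Seyfaddini, Sobhan.
$C^0$-limits of Hamiltonian paths and the Oh--Schwarz spectral invariants.
\textit{Int. Math. Res. Not.} (2013), 4920--4960.

\bibitem{Sey2} Seyfaddini, Sobhan.
The displaced disks problem via symplectic topology.
\textit{C. R. Math. Acad. Sci. Paris} \textbf{351} (2013), 841--843.

\bibitem{Sim} Simon, Carl.
A bound for the fixed point index of an area-preserving map with applications to
mechanics. \textit{Invent. Math.} \textbf{26} (1974), 187--200.

\bibitem{Tit} Tits, Jacques.
Free subgroups in linear groups. \textit{J. Algebra} \textbf{20} (1972), 250--270.

\bibitem{Ush} Usher, Michael.
The sharp energy-capacity inequality.
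\textit{Commun. Contemp. Math.} \textbf{12} (2010), 457--473.

\bibitem{Yom} Yomdin, Yosef.
Volume growth and entropy. \textit{Israel J. Math.} \textbf{57} (1987), 285--300.

\end{thebibliography}
\end{document}
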